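\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\Y}{\mathcal O}
\newcommand{\Mm}{\mathcal M}\newcommand{\Dd}{\mathcal D}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fw}{\mathfrak w}
\newcommand{\Nm}{\mathrm N}\newcommand{\tht}{{}_c\vartheta}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cor}\DeclareMathOperator{\tr}{tr}
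\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\TSym}{TSym}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\diag}{diag}

\title{On the Tamagawa number conjecture for Hecke characters:\\ all primes at once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the weak Tamagawa number conjecture, unconditionally and as one global identity, for every algebraic Hecke character of an imaginary quadratic field, at every trivial zero of its $L$-function other than the first. The main point is that the product over all primes $p$ of the second Galois cohomology groups is finite. At the first trivial zero we obtain the $p$-part of the conjecture for every $p$ for which this cohomology group is finite.
\end{abstract}

\section{Introduction}

The conjecture of Bloch and Kato \cite{BK}, \cite{Ka1} expresses the leading term of a motivic $L$-function at a non-critical integer as a regulator times a quotient of orders of Galois cohomology groups. It makes three assertions about these groups. For each prime $p$ a certain group $H^2_p$ is finite. This group vanishes for almost all $p$. Finally, its order is given by the index of a motivic class whose regulator is the $L$-value. The conjecture is called \emph{weak} when motivic cohomology is replaced by a subspace of the expected dimension.

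Let $\psi$ be a Hecke character of infinity type $(a,b)$ of an imaginary quadratic field $K$. The non-critical integers to the left of the centre are the integers $n\le\min(a,b)$. We leave aside $n=a=b$, which concerns an Artin $L$-function at $0$. The others are simple zeros of $L(\psi,s)$, and we call $n=\min(a,b)$ the first trivial zero.

Deninger \cite{De} proved the weak Beilinson conjecture at these points. Kings \cite{Ki1} compared Deninger's elements with the determinant of Galois cohomology for CM elliptic curves over a field $K$ of class number one, and Chida \cite{Ch} studied an equivariant version. Bars \cite{Ba1} extended the theorem of Kings to the characters $\varphi^a\overline\varphi^b$, where $\varphi$ is the character of such a curve. He assumes that $p$ is prime to $6$ and to the conductor, that $a\not\equiv b$ modulo $\#\Y_K^*$, and some further conditions which come from Iwasawa theory. The theorems of Kings and Bars give the $p$-part of the conjecture only if $H^2_p$ is finite, which is a question of Jannsen \cite{Ja}. This was known for regular $p$, and for all but finitely many unspecified twists when $p$ is fixed; see \cite[\S1.1.4]{Ki1}, \cite{Ba2} and \cite{Is}. These results do not bound the set of $p$ with $H^2_p\neq0$.

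Our purpose is to prove all three assertions. We allow any $K$, any $\psi$ and any $p$, whether split, inert or ramified, including $2$, $3$ and the primes of bad reduction. The main results are Theorem \ref{finite} and Theorem \ref{main}. For every $n<\min(a,b)$ they show that $\mathbf H^2=\prod_pH^2_p$ is a finite group, and give a formula whose norm to $\Q$ is
$$\prod_\tau|L'(\tau\psi,n)|=\frac{\#\mathbf H^2}{\#\mathbf H^0}\,\mathrm{Reg}.$$
On the way we remove all the hypotheses from the determinant identity of Bars (Theorem \ref{det}). That identity also holds at the first trivial zero, but there we do not prove that $H^2_p$ is finite. Nor do we prove that our subspace is the whole motivic cohomology.

Sections 2--5 follow the method of \cite{Ki1} and \cite{Ba1}. We use the description of Eisenstein classes in \cite{Ki2} and the main conjecture of Rubin \cite{Ru} in the form due to Johnson-Leung and Kings \cite{JLK}, as Burungale and Flach \cite{BF} do at the central point. The finiteness is proved in Sections 6 and 7. We show that certain cup products of elliptic units and Soul\'e elements, of varying tame level, are values of a modular symbol for one fixed Bianchi group. Hence they are killed by an integer independent of $p$. Then we show that they generate $H^2_p$ up to finite index for every $p$, and exactly for almost every $p$. The modular symbol is a variant of the cocycles of Sharifi and Venkatesh \cite{SV} and of Lecouturier, Sharifi, Shih and Wang \cite{LSSW}, who also compare its Hecke eigenvalues with those of the boundary. The idea that cup products of units should generate $H^2$ is due to McCallum and Sharifi \cite{MS}. Our auxiliary primes are used as by Thaine \cite{Th}, Kolyvagin, and Mazur and Rubin \cite{MR}.

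\section{The motive of a Hecke character}

Let $K\subset\overline K\subset\C$ be an imaginary quadratic field with ring of integers $\Y$. Let $\Phi\supset K$ be a number field with ring of integers $R$. Let $\psi$ be a Hecke character with values in $\Phi$, conductor $\ff_\psi$ and type $(a,b)$, so that $\psi((\alpha))=\alpha^a\overline\alpha^b$ for $\alpha\equiv1\bmod\ff_\psi$. We put $\psi(v)=0$ for $v\mid\ff_\psi$. The function $L(\psi,s)=\prod_v(1-\psi(v)\Nm v^{-s})^{-1}$ takes values in $\Phi\otimes\C$.

Replacing $\psi$ by $\psi\Nm^{-n}$ moves $n$ to $0$. So from now on we study $s=0$ and suppose
$$a,b\ge0,\qquad w:=a+b\ge1.$$
The first trivial zero is the case $\min(a,b)=0$. By the functional equation, $L(\psi,0)=0$ and $L'(\psi,0)\in(\Phi\otimes\R)^*$.

Call an ideal $\fg$ \emph{admissible} if $\ff_\psi\mid\fg$ and $\Y^*\to(\Y/\fg)^*$ is injective. We use the following facts \cite[\S15.3]{Ka2}. Over the ray class field $K(\fg)$ there is a unique CM elliptic curve with a torsion point $(E_\fg,t_\fg)$ which becomes $(\C/\fg,1)$ over $\C$. For $\fa$ prime to $\fg$, its conjugate by the Artin symbol $\sigma_\fa$ is $(\C/\fa^{-1}\fg,1)$. The identity of $\C$ induces an isogeny $\lambda_\fa:E_\fg\to E_\fg^{\sigma_\fa}$ over $K(\fg)$, which agrees with $\sigma_\fa$ on the torsion prime to $\fa$.

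Fix an admissible $\ff$. The action of $K$ splits the Chow motive $h_1(E_\ff)\otimes\Phi$ as $M_1\oplus\overline M_1$. On $M_1^{\otimes a}\otimes\overline M_1^{\otimes b}$ the maps $\psi(\fa)^{-1}\lambda_\fa$ form a descent datum. They define a motive $M$ over $K$ of rank one over $\Phi$. Its Betti realization is $\Phi\gamma$, where $\gamma$ is normalized so that the projection from $\TSym^wH_1(E_\ff(\C),\Q)=\TSym^w_\Q K$ is
\begin{equation}\label{proj}
y^{\otimes w}\longmapsto y^a\overline y^b\gamma .
\end{equation}
Here $\TSym$ denotes symmetric tensors. On the $p$-adic realization $V_p=(\Phi\otimes\Q_p)\gamma$ the symbol $\sigma_\fa$ acts by $\psi(\fa)$. Thus $T_p=(R\otimes\Z_p)\gamma$ is a stable lattice for every $p$, and $L(\psi,s)$ is the $L$-function of the dual of $M$. We write $T_\fp$, $V_\fp$ for the components at a prime $\fp\mid p$ of $\Phi$, and we use the same letter for a Hecke character and its $\fp$-adic Galois character.

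Let $S$ be a finite set of primes of $K$ containing those which divide $p\ff_\psi$, and put $\Y_S=\Y[1/S]$. For $v\notin S$ we have $\psi(v)\ne1$, and there is an exact triangle
\begin{equation}\label{loc}
R\Gamma(\Y_S,T_p(1))\to R\Gamma(\Y_{S\cup v},T_p(1))\to T_p/(1-\psi(v))[-2].
\end{equation}
In particular $H^2(\Y_S,T_p(1))$ is the subgroup of $H^2(\Y_{S\cup v},T_p(1))$ of classes which are locally trivial at $v$. The same holds over finite extensions of $K$.

For a complex $C=[A^{h+1}\to A^h]$ in degrees $1,2$ over a local ring $A$, the maximal minors define a map $\delta:\det_A^{-1}C\to H^1(C)$. It is compatible with quasi-isomorphisms and base change. Over a field it is the usual isomorphism if $H^2(C)=0$, and zero otherwise. By the Euler characteristic formula this applies to $R\Gamma(\Y_S,V_\fp(1))$. We say that $z\in H^1(\Y_S,V_\fp(1))$ is a \emph{zeta element} if
$$R_\fp z=\delta\bigl({\det}^{-1}_{R_\fp}R\Gamma(\Y_S,T_\fp(1))\bigr).$$
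This also makes sense for characters of finite order. The theory of elementary divisors gives the following.

\begin{lem}\label{index}
Let $z$ be a zeta element and $H^q=H^q(\Y_S,T_\fp(1))$. Then $z\neq0$ if and only if $H^2$ is finite. In that case $H^1$ has rank one and
$$R_\fp z=\Fitt(H^2)\Fitt(H^1_{\rm tors})^{-1}\cdot (H^1/H^1_{\rm tors}).$$
\end{lem}

\section{The Beilinson conjecture with its exact constant}

For an elliptic curve $E$ and an integer $c>1$ prime to $6$, let $\tht_E$ be Kato's function with divisor $c^2(0)-E[c]$. The norm under any isogeny $E\to E'$ of degree prime to $c$ takes $\tht_E$ to $\tht_{E'}$ \cite[Proposition 1.3]{Ka2}. Let $t\neq0$ be a point killed by $N$, and suppose $(c,pN)=1$. The Soul\'e element is
$${}_ce^k(t)=N^{-k}\Bigl(\tr_{[p^r]^{-1}(t)}\bigl(\tht_E(x)\cup(Nx)^{\otimes k}\bigr)\Bigr)_r ,$$
a class in $H^1$ of the base with coefficients in $\TSym^k(V_pE)(1)$. Here $x$ is the tautological point, and units are identified with their Kummer classes. The class does not depend on $N$. For an isogeny $\phi$ of degree prime to $c$, the norm compatibility gives
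\begin{equation}\label{dist}
{}_ce^k(t)=\sum_{\phi(t')=t}\phi_*\,{}_ce^k(t').
\end{equation}

Let $\mathcal H$ be the first homology of the universal curve over $Y(N)$, $N\ge3$. Over the upper half plane we identify $y=(y_1,y_2)\in\R^2=\mathcal H_\R$ with $z=y_1\tau+y_2$. The signs $\pm$ in this section depend only on $k$ and on conventions.

\begin{thm}[Beilinson, Huber--Kings, Kings; see {\cite[\S\S1.1, 1.3]{Ki2}}]\label{kings}
Let $k\ge1$ and let $t=(t_1,t_2)$ be a non-zero $N$-torsion section. There is a class $\Eis^k(t)\in H^1_\Mm(Y(N),\TSym^k\mathcal H(1))$ with the following properties.
\begin{enumerate}
\item For every $p$, and every $c\equiv1\bmod N$ prime to $6p$, its $p$-adic regulator satisfies ${}_ce^k(t)=(c^2-c^{-k})\,r_p(\Eis^k(t))$.
\item Its residue at $q=e^{2\pi i\tau}=0$ is sent by $y^{\otimes k}\mapsto y_1^k$ to $\pm B_{k+2}(\{t_1\})/(k+2)$.
\end{enumerate}
\end{thm}

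Our class is $-N^{1-k}$ times that of \cite{Ki2}, where residues are taken with respect to $q^{1/N}$ and in symmetric powers.

Let $H$ be a real Hodge structure with $F^1H_\C=0$. At a complex place the Deligne cohomology of $H(1)$ is $H_\C/iH$. We identify it with $H$ by the trace $2\,\mathrm{Re}$, as the Tamagawa number conjecture requires, and write $r_\Dd$ for the resulting regulator. On units it is the map $u\mapsto\log|u|^2$ of the class number formula.

\begin{prop}\label{real}
The series $Z(\tau,s)=\sum_{y\in t+\Z^2}y^{\otimes k}|z|^{-2s}$, continued in $s$, vanishes at $s=0$. The regulator $r_\Dd$ of the fibre of $\Eis^k(t)$ at $\tau$ is $\pm\partial_sZ(\tau,0)$.
\end{prop}

\begin{proof}
Write $y=z\mathbf e+\overline z\,\overline{\mathbf e}$, so that $\overline{\mathbf e}^{\otimes k}$ spans the line $F^0\subset\TSym^k\mathcal H_\C$. By the functional equation of Kronecker's series, $\sum z^\mu\overline z^\nu|z|^{-2s}$ with $\mu+\nu=k$ is regular at $s=0$, and vanishes there if $\mu,\nu\ge0$. This gives the first assertion.

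Put $\varphi=-\partial_sZ(\tau,0)$. Then
$$\partial_\tau\varphi=\sum_y y^{\otimes k}y_1z^{-1}|z|^{-2s}\Big|_{s=0}.$$
Since $y_1=(z-\overline z)/(\tau-\overline\tau)$, only the term $\overline z^{k+1}z^{-1}\overline{\mathbf e}^{\otimes k}$ contributes. So $\partial_\tau\varphi$ lies in $F^0$. The real vector $\partial_{\overline\tau}\partial_\tau\varphi$ then lies in $F^0\cap\overline{F^0}=0$. Hence $\partial\varphi$ is holomorphic.

Apply $y^{\otimes k}\mapsto y_1^k$ and Poisson summation in $y_2$. As $\tau\to i\infty$, the image of $\partial_\tau\varphi$ tends to
$$-\pi i\sum_{y_1\in t_1+\Z}y_1^k|y_1|^{1-2s}\Big|_{s=0}=2\pi i\,\frac{B_{k+2}(\{t_1\})}{k+2}.$$
Varying $t$ under $SL_2(\Z)$, we see that $\partial\varphi$ is a modular form of weight $k+2$ with the same residues as $\pm\Eis^k(t)$ at all cusps.

The real Deligne class of $\pm\Eis^k(t)$ is given by a smooth section $\varphi_0$ of $\TSym^k\mathcal H_\R$ on $Y(N)(\C)$. Its values are the regulators of the fibres, and $\partial\varphi_0$ is a modular form which represents the Betti class. Thus $\partial(\varphi-\varphi_0)$ is a cusp form with exact real part. It is zero by the Eichler--Shimura isomorphism. So $\varphi-\varphi_0$ is horizontal, and vanishes because $k\ge1$.
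\end{proof}

We deduce a precise form of Deninger's theorem. Specialize $\Eis^w$ at $(E_\ff,t_\ff)$, descend it to $K(\ff)$ by the normalized trace, project it to $M$, and corestrict it to $K$. Call the result $\xi_\ff$.

\begin{thm}\label{beil}
For a suitable sign, $\xi=\pm\prod_{v\mid\ff}(1-\psi(v))^{-1}\xi_\ff\in H^1_\Mm(K,M(1))$ satisfies $r_\Dd(\xi)=L'(\psi,0)\gamma$.
\end{thm}

\begin{proof}
Let $\fa$ run through the ray classes modulo $\ff$. By Proposition \ref{real} and the definition of the descent datum,
$$r_\Dd(\xi_\ff)=\pm\sum_\fa\psi(\fa)\,\frac d{ds}\Big|_{s=0}\sum_{y\in1+\fa^{-1}\ff}y^a\overline y^b|y|^{-2s}\,\gamma .$$
The ideals $y\fa$ run once through the integral ideals in the class of $\fa$, and $\psi(y\fa)=\psi(\fa)y^a\overline y^b$. The inner sums vanish at $s=0$, so we may insert the factor $\Nm\fa^{-s}$. We obtain the derivative of $L(\psi,s)$ without its Euler factors at $\ff$.
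\end{proof}

\section{Iwasawa theory}

For $\fg$ admissible and $c$ prime to $6\fg$, put $u_\fg=\tht_{E_\fg}(t_\fg)\in K(\fg)^*$. Suppose in this section that $p\mid\fg$, and let $S$ be the set of primes dividing $\fg$. Write $\mathcal G=\Gal(K(\fg p^\infty)/K)=\Delta\times\Gamma$, with $\Delta$ finite and $\Gamma\cong\Z_p^2$. The $u_{\fg p^r}$ are norm compatible and define ${}_cz\in H^1(\Y_S,\Z_p[[\mathcal G]](1))$.

\begin{thm}[{\cite[Theorem 5.2, Corollary 5.3]{JLK}; see also \cite[\S4]{BF}}]\label{mc}
Let $p$ be any prime. Make $\Lambda=R_\fp[[\Gamma]]$ a $\Z_p[[\mathcal G]]$-algebra through any character of $\Delta$, and let $C=R\Gamma(\Y_S,\Z_p[[\mathcal G]](1))\otimes^{\mathbb L}\Lambda$. Then $H^0(C)=0$, $H^1(C)$ has rank one, and $H^2(C)$ is torsion. Moreover $(c^2-\sigma_c)^{-1}{}_cz$ is a basis of $\det_\Lambda^{-1}C\subset H^1(C)\otimes\mathrm{Frac}\,\Lambda$.
\end{thm}

Let $\rho$ be a Hecke character of conductor dividing $\fg p^\infty$, whose type has non-negative entries. We allow $\rho$ to have finite order. The specialization $\sigma\mapsto\rho(\sigma)^{-1}$ sends ${}_cz$ to
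$${}_cz_\fg(\rho)=\lim_r\cores_{K(\fg p^r)/K}(u_{\fg p^r}\otimes1)\in H^1(\Y_S,R_\fp(\rho)(1)).$$

\begin{prop}\label{descent}
The class $(c^2-\rho(\sigma_c)^{-1})^{-1}{}_cz_\fg(\rho)$ is a zeta element for $\rho$.
\end{prop}

\begin{proof}
Take the character $\rho^{-1}|_\Delta$ in Theorem \ref{mc}, and let $\mathfrak P$ be the kernel of the specialization $\Lambda\to R_\fp$. The complex $C$ is perfect of amplitude $[0,2]$, and $C\otimes^{\mathbb L}R_\fp=R\Gamma(\Y_S,R_\fp(\rho)(1))$. Since $H^0(K,\Phi_\fp(\rho)(1))=0$, the localization $C_{\mathfrak P}$ has the form $[\Lambda_{\mathfrak P}^{h+1}\to\Lambda_{\mathfrak P}^h]$. In particular its $H^1$ is torsion free.

Comparing complex absolute values gives $c^2-\sigma_c\notin\mathfrak P$. So in $H^1(C_{\mathfrak P})$ the element $(c^2-\sigma_c)^{-1}{}_cz$ is the image under $\delta$ of a basis of $\det^{-1}_\Lambda C$. Now reduce modulo $\mathfrak P$.
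\end{proof}

\begin{cor}\label{generic}
There are infinitely many characters $\eta$ of finite order of $\Gamma$ such that ${}_cz_\fg(\eta^{-1})$ and ${}_cz_\fg(\rho\eta)$ are non-torsion for every $c$.
\end{cor}

\begin{proof}
The formation of $H^2(C)$ commutes with specialization, and $H^2(C)$ is torsion. By Lemma \ref{index}, the characters $\eta$ which fail are therefore zeros of one non-zero element of $\Lambda$. The characters of finite order are Zariski dense.
\end{proof}

\section{The comparison between $r_p$ and the elliptic units}

Let $\fb$ be a fractional ideal prime to $c$, and let $y\in K\setminus\fb$ be integral at $c$. The identity of $\C$ identifies the rational Tate modules of $\C/\fb$ and $E_\ff$. Denote by $e_\psi(y,\fb)$ the image under \eqref{proj} of the element ${}_ce^w(y)$ of the curve $\C/\fb$. It lies in $H^1(F,V_p(1))$ for any large number field $F$. If $y$ and $\fb$ are integral at $p$, the same formula defines it with coefficients in $T_p(1)$: the point $x=y'/p^r$, with $y'\in y+\fb$, is given the weight $y'^a\overline{y'}^b\gamma\bmod p^r$. By \eqref{dist},
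\begin{equation}\label{rules}
e_\psi(y,\fb)=\sum_{y'\in(y+\fb)/\fb'}e_\psi(y',\fb'),\qquad e_\psi(\alpha y,\alpha\fb)=\alpha^a\overline\alpha^be_\psi(y,\fb)
\end{equation}
for $\fb'\subset\fb$ and $\alpha\in K^*$ prime to $c$.

\begin{prop}\label{comp}
For any admissible $\ff$, and $c$ prime to $6p\ff$, we have in $H^1(K,V_p(1))$
$${}_cz_{\ff p}(\psi)=\prod_{v\mid p,\ v\nmid\ff}(1-\psi(v))\cdot\cores_{K(\ff)/K}e_\psi(1,\ff).$$
\end{prop}

\begin{proof}
Put $s_\fg=\cores_{K(\fg)/K}e_\psi(1,\fg)$. Restriction to a large number field is injective, and takes $s_\fg$ to $\sum_\fa\psi(\fa)e_\psi(1,\fa^{-1}\fg)$. Here $\fa$ runs through representatives, prime to $cp$, of the ray classes modulo $\fg$.

Let $v\mid p$. Split $1+\fa^{-1}\fg$ into classes $y$ modulo $\fa^{-1}\fg v$, and apply \eqref{rules}. The $y$ prime to $v$ give $s_{\fg v}$, because the ideals $y\fa$ represent the ray classes modulo $\fg v$. If $v\mid\fg$ there are no other $y$. If $v\nmid\fg$ there is one more for each $\fa$. It contributes $\psi(v)\psi(\fa')e_\psi(1,\fa'^{-1}\fg)$, where $\fa'=y\fa v^{-1}$. Thus $s_{\fg v}=s_\fg$ in the first case, and $s_{\fg v}=(1-\psi(v))s_\fg$ in the second.

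Finally, suppose $p\mid\fg$. Then $[p^r]^{-1}(t_\fg)=\mathrm{Spec}\,K(\fg p^r)$. At the point $x=p^{-r}$ the unit is $u_{\fg p^r}$ and the weight is $\gamma$. Hence $s_\fg={}_cz_\fg(\psi)$.
\end{proof}

We can now state the determinant identity of \cite{Ba1} without hypotheses.

\begin{thm}\label{det}
Let $a,b\geq0$ and $w\ge1$. The class $\xi$ satisfies $r_\Dd(\xi)=L'(\psi,0)\gamma$. For every prime $\fp\mid p$ of $\Phi$ and every $S$, the $\fp$-component of $\prod_{v\in S}(1-\psi(v))\,r_p(\xi)$ is a zeta element.
\end{thm}

\begin{proof}
By \eqref{loc} the assertion is independent of $S$. Take for $S$ the primes dividing $\ff p$, and take $c$ congruent to $1$ modulo a positive integer in $6p\ff$. Then combine Theorems \ref{kings} and \ref{beil} with Propositions \ref{comp} and \ref{descent}.
\end{proof}

\section{Cup products and Bianchi groups}

In this section we suppose $a,b\ge1$ and $a\ne b$. Put $\rho=\psi\Nm^{-1}$, of type $(i,j)=(a-1,b-1)$, and $n=i+j\geq1$. Fix a positive integer $N\in6\ff_\psi$ and an integer $c>1$ with $c\equiv1\bmod N$. Let $p\nmid c$, and let $S$ be the set of primes dividing $pN$. For a multiple $\fg$ of $N$ prime to $c$, the element $u_\fg$ is a unit, and we have the class
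$$b_\fg:=e_\rho(1,\fg)\in H^1(\Y_{K(\fg),S},T_p).$$
We are going to bound the order of the cup products of these classes.

\subsection{Eisenstein symbols}

Let $E=E_{(N)}$ and $A=E\times E$. Let $N_0$ be the $2$-part of $N$, and put $m=cN_0$. The monoid $\Sigma=\{g\in M_2(\Y):g\equiv1\bmod m\}$ acts on $A$ by isogenies. Let $\mathcal T$ be the set of torsion points of $A$ whose $m$-primary part is killed by $N_0$ and has both coordinates non-zero. Then $g^{-1}\mathcal T=\mathcal T$ for $g\in\Sigma$.

Let $\alpha_1,\alpha_2\in\mathbb P^1(K)$ be the coordinate axes. Put $\mathcal C=\Sigma\alpha_1\sqcup\Sigma\alpha_2$ and $\partial g=[g\alpha_2]-[g\alpha_1]$. The columns of $g$ can be chosen independently, so the $\partial g$ generate the group $\Div^0\mathcal C$ of divisors of degree zero on $\mathcal C$. Let $g$ act by $g\otimes\overline g$ on
$$W_0=\TSym^i(\Y^2)\otimes_\Y\TSym^j(\Y^2),\qquad W=W_0\otimes_\Y K.$$

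\begin{definition}
An \emph{Eisenstein symbol} with values in a $K$-vector space $H$ is a family $\Theta_g(t)\in W\otimes_KH$, for $g\in\Sigma$ and $t\in\mathcal T$, such that
\begin{enumerate}
\item[\rm(E1)] $\sum n_\nu\Theta_{g_\nu}(t)=0$ whenever $\sum n_\nu\partial g_\nu=0$;
\item[\rm(E2)] $\Theta_{gh}(t)=\sum_{gt'=t}g\,\Theta_h(t')$.
\end{enumerate}
\end{definition}

\begin{prop}\label{vanish}
Let $\Theta$ be an Eisenstein symbol. Let $t=(t_1,t_2)\in\mathcal T$ be killed by a multiple $N_1$ of $m$. Suppose that $t_1$ and $t_2$ have non-zero components at every prime of $K$ above $3$. Then $\Theta_g(t)=0$ for all $g\equiv1\bmod N_1$.
\end{prop}

\begin{proof}
We may suppose $H=K$. By (E1) we regard $\Theta(t)$ as a homomorphism $\Div^0\mathcal C\to W$. By (E2) it is equivariant for the principal congruence subgroup $\Gamma\subset SL_2(\Y)$ of level $N_1$. So it has a class in $H^1(\Gamma,W)$. In Steps 1--3 the point $t\in\mathcal T$ is arbitrary.

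\emph{Step 1.} Choose a prime element $\lambda\equiv1\bmod N_1$ with $|\lambda|\ge3$. The matrices $g\equiv1\bmod N_1$ of determinant $\lambda$ form $\Nm\lambda+1$ cosets $\Gamma g_\nu$. Their kernels on $A$ are the lines of $A[\lambda]$, and they fix $t$. Let $\mathsf T$ be the corresponding Hecke operator, $(\mathsf T\phi)(D)=\sum g_\nu^{-1}\phi(g_\nu D)$. Using (E2) for the $g_\nu$ and for the scalar $\lambda$, we get
$$\mathsf T\Theta(t)=\Nm\lambda\,\Theta(t)+\sum_{s\in A[\lambda]}\Theta(t+s)=(\Nm\lambda+\lambda^{-i}\overline\lambda^{-j})\Theta(t).$$

\emph{Step 2.} Let $\alpha\in\mathbb P^1(K)$. Its stabilizer $\Gamma_\alpha$ is a lattice in a unipotent group. Split $\Y^2$ as the sum of $\alpha\cap\Y^2$ and a complement. We can then take for the $g_\nu$ the matrix $\diag(\lambda,1)$ and $\Nm\lambda$ matrices in $\diag(1,\lambda)\Gamma_\alpha$. So $\mathsf T$ acts on $H^1(\Gamma_\alpha,W_\C)$, compatibly with restriction.

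This space is the cohomology of the complexified Lie algebra of the unipotent group. It is a sum of two lines, on which $\diag(d_1,d_2)$ acts by $d_1^{-1}d_2^{i+1}\overline d_1^{\,j}$ and $d_1^i\overline d_1^{\,-1}\overline d_2^{\,j+1}$. Hence $\mathsf T=\diag(\lambda,1)^{-1}+\Nm\lambda\diag(1,\lambda)^{-1}$ acts on it by $\lambda\overline\lambda^{-j}+\overline\lambda\lambda^{-i}$. This number has absolute value at most $2|\lambda|<\Nm\lambda-1$. By Step 1, the class of $\Theta(t)$ restricts to zero on every $\Gamma_\alpha$.

\emph{Step 3.} Since $i\ne j$, the map $H^1(\Gamma,W_\C)\to\prod_\alpha H^1(\Gamma_\alpha,W_\C)$ is injective. This is the vanishing of cuspidal cohomology in non-parallel weight (\cite[II.6.12]{BW}, \cite[\S3]{Ha}). So the class of $\Theta(t)$ is zero, and
$$\Theta(t)([\beta]-[\alpha])=f_\beta(t)-f_\alpha(t)$$
for a $\Gamma$-equivariant function $\alpha\mapsto f_\alpha(t)$ on $\mathcal C$. The vector $f_\alpha(t)$ lies in the highest weight line $W_\alpha=W^{\Gamma_\alpha}$. These lines are distinct, because $n\geq1$, and $gW_\alpha=W_{g\alpha}$. Hence the $f_\alpha(t)$ are unique, and (E2) gives
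\begin{equation}\label{f}
f_{g\alpha}(t)=\sum_{gt'=t}gf_\alpha(t').
\end{equation}

\emph{Step 4.} Let $t$ be as in the statement, and put $f=f_{\alpha_1}$. Write $t=t'+s$, where $s$ is the $3$-primary part. Let $N'$ be the prime-to-$3$ part of $N_1$. Choose a power $Q>1$ of $3$ with $Q\equiv1\bmod N'$ and $Qs=0$. By \eqref{f} for $\diag(1,Q)$,
$$f(\,\cdot\,,t_2)=\sum_{Qy=t_2}f(\,\cdot\,,y).$$
For each such $y$, the hypothesis on $t_2$ gives $N'\Y y\supset E[Q]$. The matrices $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with $x\in N'\Y$ show that $f(\,\cdot\,,y)$ is invariant under translation by $E[Q]$. Hence so is $f(\,\cdot\,,t_2)$, and in particular $f(t)=f(t_1',t_2)$.

Now \eqref{f} for $\diag(Q,1)$ reads $f(t_1',t_2)=Q^{n+2}f(t_1',t_2)$. So $f_{\alpha_1}(t)=0$. By symmetry $f_{\alpha_2}(t)=0$, and thus $\Theta_1(t)=0$. If $g\equiv1\bmod N_1$, all points of $g^{-1}(t)$ have $3$-primary part $s$. The same argument applies to them, and (E2) gives $\Theta_g(t)=0$.
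\end{proof}

\subsection{The symbol attached to the theta function}

We work over the integers of a number field $F\supset K(N)(E[c])$, with enough primes inverted. These primes do not depend on the exponent $r$ below. For $\alpha\in\mathcal C$, let $E_\alpha\subset A$ be the elliptic curve with direction $\alpha$, and put $Z_\alpha=E_\alpha+A[c]$. Consider
$$\omega=\tht_E(x_1)\cup\tht_E(x_2),\qquad g_*\omega\in H^2\bigl(A\setminus(Z_{g\alpha_1}\cup Z_{g\alpha_2}),\Z/p^r(2)\bigr).$$

\begin{lem}\label{manin}
If $\sum n_\nu\partial g_\nu=0$, then $\omega'=\sum n_\nu g_{\nu*}\omega$ vanishes on the complement $U$ of all the $Z_{g_\nu\alpha_1}$ and $Z_{g_\nu\alpha_2}$.
\end{lem}

\begin{proof}
The residue of $\omega$ along $E\times\{y\}$, for $y\in E[c]$, is $\ord_y(\tht_E)$ times $\tht_E$, up to a fixed sign. Let $g\in\Sigma$ and $\alpha=g\alpha_1$. As $g$ is the identity on $A[c]$, it maps $E\times\{y\}$ to $E_\alpha+(0,y)$ by an isogeny of degree prime to $c$ followed by a translation. So the residue of $g_*\omega$ along this curve is $\ord_y(\tht_E)$ times the translate of $\tht_{E_\alpha}$. It depends on $g$ only through $\alpha$. The same holds along $Z_{g\alpha_2}$, with the opposite sign. Thus $\omega'$ has no residues, and by purity it extends to $H^2(A,\Z/p^r(2))$.

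We have $[p]^{-1}U\subset U$, so $[p]_*$ acts compatibly on the cohomology of $A$ and of $U$. It fixes $\omega$ and commutes with every $g_*$, so it fixes $\omega'$. But it acts by $p^{4-q}$ on the $q$-th cohomology of the fibres of $A$, so it is nilpotent on $H^2(A,\Z/p^r(2))$. Hence $\omega'=0$.
\end{proof}

For $\alpha\in\mathcal C$, the group $E_\alpha[N_0]$ is $E[N_0]\times0$ or $0\times E[N_0]$. So a point $t\in\mathcal T$ lies on no $Z_\alpha$, and neither do the points of $[p^r]^{-1}(t)$. If $N't=0$, define $\Theta_g(t)$ as the image of
$$N'^{-n}\Bigl(\tr_{[p^r]^{-1}(t)}\bigl(g_*\omega(x)\cup(N'x)^{\otimes n}\bigr)\Bigr)_r$$
under $x^{\otimes n}\mapsto x^{\otimes i}\otimes\overline x^{\otimes j}$. Then
$$N'^n\Theta_g(t)\in W_0\otimes_\Y H^2(\Y_{F,S'},T_p(1))$$
for $t$ rational over $F$ and $S'$ large.

These classes satisfy (E1) by Lemma \ref{manin}, and (E2) by the projection formula. Both relations hold integrally after multiplication by $N'^n$, where $N'$ kills the points involved. They hold over any $F$ over which $t$ is rational, if the sum in (E2) is read as the trace from $g^{-1}(t)$. By the K\"unneth formula,
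\begin{equation}\label{kun}
\text{the coordinate of $\Theta_1(t)$ given by $x_2^i\overline x_2^{\,j}$ is }\ \tht_E(t_1)\cup e_\rho(t_2,N\Y).
\end{equation}

\subsection{The tame levels}

\begin{thm}\label{cup}
There are a multiple $N_1$ of $cN$ and an integer $n_1\ge1$, both independent of $p$, with the following property. Let $\fn$ be a product of distinct primes $(\lambda)\nmid p$ with $\lambda\equiv1\bmod N_1$, and let $\sigma\in\Gal(K(N\fn)/K)$. Then
$$n_1\cdot\cores_{K(N\fn)/K}(\sigma u_{N\fn}\cup b_{N\fn})=0\quad\text{in }H^2(\Y_S,T_p(1)).$$
\end{thm}

\begin{proof}
The class is locally trivial outside $S$. By \eqref{loc} it lies in $H^2(\Y_S,T_p(1))$, and we may enlarge $S$ to prove that it vanishes.

Choose integral ideals $\fa$, prime to $cN$, which represent the ray classes modulo $N$. Put $N_1=cN\prod\Nm\fa$. In $A(\C)=(\C/N\Y)^2$ consider the finitely many points
$$t=(1+y,1),\qquad y\in E[\fa].$$
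They satisfy the hypotheses of Proposition \ref{vanish}. Apply that proposition to the universal Eisenstein symbol, whose space $H$ is defined by generators and by the relations (E1) and (E2). We find that for each $g\equiv1\bmod N_1$, a positive multiple of each coordinate of $\Theta_g(t)$ is a finite $\Y$-linear combination of coordinates of these relations. This combination does not depend on $p$.

The congruence subgroup $\Gamma$ of level $N_1$ is finitely generated and has finitely many cusps. So the $\partial g$ with $g\equiv1\bmod N_1$ span a finitely generated $\Z[\Gamma]$-module, and it is enough to treat finitely many $g$. Only finitely many torsion points then occur. We obtain a number field $F$ and an integer $n_0\ge1$, independent of $p$, such that integrally over $F$
\begin{equation}\label{n0}
n_0\Theta_g(t)=0\quad\text{for all these $t$ and all }g\equiv1\bmod N_1.
\end{equation}

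Write $\fn=(\nu)$ with $\nu\equiv1\bmod N_1$. Write $\sigma=\sigma_\fa\sigma'$ with $\sigma'$ in $\Gal(K(N\fn)/K(N))=(\Y/\fn)^*$. Dividing the lattices by $\nu$ and using \eqref{dist}, we get
$$\sigma u_{N\fn}=\prod_{y\in E[\fa]}\tht_E(1+y+s_1),\qquad b_{N\fn}=\rho(\fn)\,e_\rho(1+s_2,N\Y),$$
where $s_1$ and $s_2$ generate $E[\fn]$. Let $\mathcal L=\Y\cdot(s_1,s_2)\subset A[\fn]$.

For each $\mathfrak d\mid\fn$, the group $\mathcal L[\mathfrak d]$ is the kernel of some $g\equiv1\bmod N_1$, namely a product of matrices as in Step 1 above. This $g$ is invertible on $W_0\otimes\Z_p$. By (E2) and \eqref{n0}, the trace of $\Theta_1$ over $t+\mathcal L[\mathfrak d]$ is killed by $n_0$. By inclusion and exclusion, so is the trace over the points $t+s$ where $s$ generates $\mathcal L$.

These generators form one free orbit of $\Gal(K(N\fn)/K(N))$. Summing over $y$ and using \eqref{kun}, we see that $n_0$ kills the restriction to $F$ of $\cores_{K(N\fn)/K(N)}(\sigma u_{N\fn}\cup b_{N\fn})$. We can take $n_1=n_0[F:K]$.
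\end{proof}

\section{The finiteness of $H^2$}

\begin{thm}\label{finite}
If $a,b\ge1$, then $H^2(\Y[1/p\ff_\psi],T_p(1))$ is finite for every $p$, and is zero for all but finitely many $p$.
\end{thm}

We may enlarge $\Phi$ and, by \eqref{loc}, the set of inverted primes. If $a=b$, then $T_p(1)$ is a sum of copies of $\Z_p(a+1)$ over $F=K(\ff)$. We have $H^2(\Y_F[1/p\ff],\Z_p(a+1))\cong K_{2a}(\Y_F[1/\ff])\otimes\Z_p$ \cite[Theorem VI.8.2]{We}, and this $K$-group is finite by Quillen and Borel. The theorem follows by restriction and corestriction. So we suppose $a\ne b$, and keep the notation of Section 6.

\subsection{What the cup products detect}

Fix $\fp\mid p$. Put $H=H^2(\Y_S,T_\fp(1))$, and let $H'\subset H$ be the submodule generated by the cup products of Theorem \ref{cup}. Thus $n_1H'=0$.

Let $T^\vee=\Hom_{R_\fp}(T_\fp,\Phi_\fp/R_\fp)$. By Poitou--Tate duality, the dual of $H$ is $H^1_c(\Y_S,T^\vee)$. An element of this group is represented by a cocycle $x$, unramified outside $S$, together with elements $m_v\in T^\vee$ for $v\in S$, such that the restriction of $x$ to $G_{K_v}$ is the coboundary of $m_v$.

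Let $\fn$ be as in Theorem \ref{cup}, and put
$$\fg=N\fn,\qquad L=K(\fg),\qquad G=\Gal(L/K),\qquad\Omega=K(N_1\fn p^\infty).$$
The extension $\Omega/K$ is abelian and trivializes all our modules. We shall use Sah's lemma: if $\sigma\in\Gal(\Omega/K)$ acts on a module by a scalar $\beta$, then $\beta-1$ kills the kernel of the restriction from $H^1(K,\cdot)$ to $\Hom(G_\Omega,\cdot)$. The same holds with $L$ in place of $K$.

After a choice of bases, the classes $x$, $\sigma u_\fg$ and $\sigma b_\fg$ restrict to homomorphisms from $G_\Omega$ to $\Phi_\fp/R_\fp$, $\Z_p$ and $R_\fp$. For $g\in G_\Omega$ put
$$U(g)=\sum_{\sigma\in G}(\sigma u_\fg)(g)\,\sigma^{-1},\qquad B(g)=\sum_{\sigma\in G}(\sigma b_\fg)(g)\,\sigma\quad\in R_\fp[G].$$

Let $\fl=(\lambda)\nmid p$ be a prime with $\lambda\equiv1\bmod N_1\fn$, and let $q=\Nm\fl$. The extension $L'=K(\fg\fl)$ of $L$ is cyclic of degree $q-1$. It is totally ramified above $\fl$ and unramified outside $N\fl$. By \eqref{dist} for the isogeny $\lambda$,
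\begin{equation}\label{euler}
\Nm_{L'/L}u_{\fg\fl}=1,\qquad\cores_{L'/L}b_{\fg\fl}=(1-\rho(\fl))\,b_\fg .
\end{equation}
Let $\tau$ generate $\Gal(L'/L)$, and put $D_\fl=\sum_{\nu=0}^{q-2}\nu\tau^\nu$. Fix a place $\fw\mid\fl$ of $\overline K$, with Frobenius element $\mathrm{Fr}$. The next lemma is the argument of \cite{Th}.

\begin{lem}\label{thaine}
There is $\kappa\in L^*$ such that $D_\fl u_{\fg\fl}=\kappa$ modulo $(q-1)$-th powers in $L'$, and such that the valuations of $\kappa$ outside $N\fl$ are divisible by $q-1$. If $p^\mu\mid q-1$, there is a unit $\epsilon\in\Z_p^*$ such that
$$\ord_\fw(\sigma\kappa)\equiv\epsilon\cdot(\sigma u_\fg)(\mathrm{Fr})\bmod p^\mu\quad\text{for all }\sigma\in G.$$
\end{lem}

\begin{proof}
By \eqref{euler}, $u_{\fg\fl}=\tau\alpha/\alpha$ for some $\alpha\in L'^*$. Take $\kappa=\Nm_{L'/L}\alpha^{-1}$. Then $D_\fl u_{\fg\fl}=\alpha^{q-1}\kappa$, which gives the first two assertions.

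The points of $E_\fg[\fl]$ reduce to zero above $\fl$, so $u_{\fg\fl}\equiv u_\fg$ modulo all primes above $\fl$. If $\pi$ is a uniformizer of $L'$ at $\fw$, then $\zeta=\tau\pi/\pi$ generates $(\Y/\fl)^*$. It follows that $\sigma u_\fg\equiv\zeta^{-\ord_\fw(\sigma\kappa)}\bmod\fw$. Now raise this to the power $(q-1)/p^\mu$.
\end{proof}

\begin{prop}\label{detect}
If $x\in H^1_c(\Y_S,T^\vee)$ is orthogonal to $H'$, then
$$x(g)U(g)B(g)=0\quad\text{in }(\Phi_\fp/R_\fp)[G]\quad\text{for all }g\in G_\Omega.$$
\end{prop}

\begin{proof}
Choose $p^\mu>1$ which kills the cocycle $x$ and the $m_v$. Since $i\ne j$, the character $\rho$ has infinite order on the absolute Galois group of the $p$-cyclotomic tower of $K(N_1\fn)$. So $g$ is a limit of elements $g'$ of this group with $\rho(g')\neq1$. Apply Chebotarev's theorem near such a $g'$. We get $\fl$ and $\mathrm{Fr}$ as above, such that $x$, the $\sigma u_\fg$ and the $\sigma b_\fg$ take the same values modulo $p^\mu$ at $\mathrm{Fr}$ and at $g$. Moreover $d=1-\rho(\fl)$ satisfies
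$$0\neq d\in p^\mu R_\fp,\qquad q-1\in p^\mu dR_\fp .$$

Let $\sigma\in G$, lift it to $L'$, and put $y=\cores_{L'/K}(D_\fl\sigma u_{\fg\fl}\cup b_{\fg\fl})\in H'$. The group $H_\fl=H^2(\Y_{S\cup\fl},T_\fp(1))$ is the top cohomology, so its formation commutes with reduction modulo $q-1$. By Lemma \ref{thaine} and \eqref{euler},
$$y\equiv d\cores_{L/K}(\sigma\kappa\cup b_\fg)\bmod(q-1)H_\fl .$$
Hence $y=dy_0$, where $y_0\in H_\fl$ is congruent to $\cores_{L/K}(\sigma\kappa\cup b_\fg)$ modulo $p^\mu$.

Lift $x$ to $\tilde x\in H^1_c(\Y_{S\cup\fl},T^\vee)$ by choosing $m_\fl$ with $(\mathrm{Fr}-1)m_\fl=x(\mathrm{Fr})$. On $T^\vee$ the operator $\mathrm{Fr}-1$ is $(\rho(\fl)q)^{-1}-1\in d(1+p^\mu R_\fp)$. So $m_\fl$ exists, and $dm_\fl=x(\mathrm{Fr})$. All other components of $d\tilde x$ are zero. Therefore
$$0=\langle x,y\rangle=\langle d\tilde x,y_0\rangle=\pm\,\mathrm{inv}_\fl\bigl(x(\mathrm{Fr})\cup y_0\bigr).$$
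The prime $\fl$ splits completely in $L$, and $b_\fg$ is unramified above it. So the last expression is
$$\pm\,x(\mathrm{Fr})\sum_{\sigma'\in G}\ord_\fw(\sigma'\sigma\kappa)\,(\sigma'b_\fg)(\mathrm{Fr}).$$
By Lemma \ref{thaine}, this is a unit times the coefficient of $\sigma^{-1}$ in $x(g)U(g)B(g)$.
\end{proof}

\subsection{A fixed prime}

We prove that $H$ is finite. Take $N$ divisible by $p$, and take $\eta$ as in Corollary \ref{generic} for $\fg=(N)$. Multiplying $N$ by a power of $p$, we may suppose that $\eta$ factors through $K(N)$. Then choose $c$, and take $\fn=1$.

The homomorphisms $U_\eta=\eta\circ U$ and $B_\eta=\eta\circ B$ are the restrictions to $G_\Omega$ of ${}_cz_\fg(\eta^{-1})$ and ${}_cz_\fg(\rho\eta)$, by Proposition \ref{comp}. They are non-zero by Sah's lemma. So there is $g_0\in G_\Omega$ with $\beta=U_\eta(g_0)B_\eta(g_0)\ne0$. Choose $p^s\in\beta\fp$. For every $h\in G_\Omega$, the value of $U_\eta B_\eta$ at $g_0h^{p^s}$ is $\beta$ times a unit.

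Let $x$ be orthogonal to $H'$. By Proposition \ref{detect}, $\beta$ kills $x(g_0)$ and $x(g_0h^{p^s})$. Hence $p^s\beta$ kills the restriction of $x$ to $G_\Omega$.

The character $\psi$ is non-trivial on every $G_{K_v}$. For $v\nmid p$ this is because $w\ne0$, and for $v\mid p$ because $a,b\ne0$. So the groups $H^0(K_v,T^\vee)$ are finite. Together with Sah's lemma, this shows that the kernel of $H^1_c(\Y_S,T^\vee)\to\Hom(G_\Omega,T^\vee)$ has finite exponent. Thus $H/H'$ has finite exponent. Since $n_1H'=0$ and $H$ is finitely generated, $H$ is finite.

\subsection{Almost all primes}

Now $N$ and $c$ must be independent of $p$. By Corollary \ref{generic} at the prime $2$, we can choose them, together with a character $\eta$ of $\Gal(K(N)/K)$, so that $u=\sum_\sigma\sigma u_N\otimes\eta(\sigma)^{-1}$ is not torsion in $\Y_{K(N)}^*\otimes R$. Put $\theta=\rho\eta$ and $\F=R/\fp$. For all but finitely many $\fp$ we have:
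\begin{enumerate}
\item[(a)] $p>w+1$, $p\nmid n_1N_1(c^{n+2}-1)[K(N_1):K]$, and $p$ is unramified in $\Phi$;
\item[(b)] $u\ne0$ in $K(N)^*\otimes\F$;
\item[(c)] $\psi$ and $\theta$ are non-trivial modulo $\fp$ on $G_{K_v}$ for every $v\mid N$.
\end{enumerate}
For (c), note that a Hecke character of non-zero weight is either ramified at $v$, or has at $v$ a value different from $1$. We show that $H=0$ for these $\fp$.

Let $v\mid p$. On $\Y_v^*$, a character of type $(a',b')$ and conductor prime to $p$ acts through $y^{-a'}\overline y^{-b'}$. By (a), it follows that $\psi$ and $\psi\eta$ are ramified modulo $\fp$ at $v$. For $\theta$ there are two cases, and the first occurs for at least one $v\mid p$:
\begin{equation}\label{cases}
\text{$\theta$ is ramified modulo $\fp$ at $v$ and $\theta(v)\in\fp$},\quad\text{or}\quad\text{$R_\fp(\theta)$ is unramified at $v$.}
\end{equation}
By Sah's lemma, restriction to $G_\Omega$ is therefore injective on $H^1_c(\Y_S,T^\vee)$, on $H^1(K,\F(\theta^{-1}))$ and on $H^1(K,\F(\theta)(1))$. It is also injective on $L^*\otimes\F$, because $L$ contains no primitive $p$-th root of unity. As $p>3$, any three non-zero homomorphisms from $G_\Omega$ to $\F$-vector spaces are simultaneously non-zero at some element.

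\emph{The choice of $\fn$.} Let $Y\subset H^1(K,\F(\theta^{-1}))$ be the space of everywhere unramified classes, and let $r=\dim Y$. Let $X\subset H^1(K,\F(\theta)(1))$ be the Selmer group for the orthogonal local conditions. The Greenberg--Wiles formula \cite[8.7.9]{NSW} gives $\dim X=r+1$. Fix $s\ge1$ with $(p-1)p^{s-1}>2r$.

We construct $\fn=\fl_1\cdots\fl_r$ one prime at a time. At each stage write $G=G'\times P$, where $P$ is the $p$-part. Let $\varepsilon\in\F[G']$ be the idempotent of $\eta$, and put $D_\fn=\prod_{\fl\mid\fn}D_\fl$. We keep the condition
\begin{equation}\label{kol}
\varepsilon D_\fn u_{N\fn}\ne0\quad\text{in }L^*\otimes\F,
\end{equation}
which holds for $\fn=1$ by (b).

Suppose that fewer than $r$ primes have been chosen. Take a non-zero class in $X$ and a non-zero class in $Y$ which are locally trivial at these primes. Take an element of $G_\Omega$ at which these two classes and the class \eqref{kol} are all non-zero. Choose the next prime $\fl$ with Frobenius close to this element, and split completely in $K(N_1\fn p^s)$. By Lemma \ref{thaine}, $\varepsilon D_\fn\kappa$ has non-zero valuation at $\fw$. It remains non-zero in $L'^*\otimes\F$, which is \eqref{kol} for $\fn\fl$.

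After $r$ steps, the map from $Y$ to the sum of the unramified local groups at $\fl_1,\dots,\fl_r$ is injective, and the corresponding map from $X$ is surjective. Let $I$ be the augmentation ideal of
$$\varepsilon\F[G]=\F[P]=\F[t_1,\dots,t_r]/(t_1^{q_1},\dots,t_r^{q_r}),\qquad q_\nu\ge p^s.$$

\emph{The map $\varepsilon U$ is non-zero modulo $I^{r+1}$.} We have $(\tau-1)^2D_\fl\equiv0\bmod p$, so $I^{r+1}D_\fn=0$. On the other hand, the coefficient of $1$ in $\varepsilon D_\fn U(g)$ is the value at $g$ of the class \eqref{kol}. This is non-zero for some $g$.

\emph{The map $\varepsilon B$ is non-zero modulo $I^{r+1}$.} Let $R'=R_\fp[\zeta_{p^s}]$, with uniformizer $\varpi=\zeta_{p^s}-1$. Let $\chi$ be a character of $P$ which has order $p^s$ on the inertia group of each $\fl_\nu$. Put $T'=R'(\theta\chi)$ and $S'=S\cup\{\fl_1,\dots,\fl_r\}$.

We claim that $H^1(\Y_{S'},T'^\vee)$ has no non-zero class which is locally trivial on $S'$. It is enough to consider a class killed by $\varpi$. It comes from $y\in H^1(\Y_{S'},\F(\theta^{-1}))$, and for $v\in S'$ the localization $y_v$ is a boundary from $H^0(K_v,T'^\vee)$. By (c) and \eqref{cases}, $y_v$ is unramified for $v\in S$. At $\fl_\nu$ the group $H^0$ has length one, and its non-zero elements have ramified boundary. Global reciprocity against $X$ shows that $y$ is unramified at each $\fl_\nu$. So $y$ lies in $Y$ and is trivial at each $\fl_\nu$. Hence $y=0$, as claimed.

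Poitou--Tate duality now gives $H^2(\Y_{S'},T'(1))=\bigoplus_{v\in S'}H^2(K_v,T'(1))$. By (c) and \eqref{cases}, its Fitting ideal is generated by
$$\varpi^r\prod_{v\mid p}(1-\theta\chi(v)).$$
The module $H^1(\Y_{S'},T'(1))$ is torsion free, and $c^2-\theta\chi(\sigma_c)^{-1}$ is a unit by (a). Apply Lemma \ref{index} and Propositions \ref{descent} and \ref{comp} to $\theta\chi$, with $\ff=N\fn$. The Euler factors at $p$ cancel, and we find that $\cores_{L/K}(b_\fg\otimes1)$ is $\varpi^r$ times a generator of $H^1(\Y_{S'},T'(1))$.

The restriction of this class to $G_\Omega$ is $\eta\chi\circ B$, and the restriction of the generator is non-zero modulo $\varpi$. So $\eta\chi(B(g))$ has valuation exactly $r$ for some $g$. As $p$ has valuation greater than $r$, it follows that $\varepsilon B(g)\notin I^{r+1}$.

\emph{Conclusion.} Suppose $H\ne0$. Then there is $x\neq0$ in $H^1_c(\Y_S,T^\vee)$ killed by $\fp$. It is orthogonal to $H'$, because $H'=0$ by (a). Choose $g\in G_\Omega$ such that $x(g)\ne0$, and such that neither $\varepsilon U(g)$ nor $\varepsilon B(g)$ lies in $I^{r+1}$. The product of their initial forms has degree at most $2r<p^s$, so it is non-zero in $\F[P]$. Hence $x(g)U(g)B(g)\ne0$. This contradicts Proposition \ref{detect}, and Theorem \ref{finite} is proved. \qed

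\section{The global formula}

Suppose $a,b\ge1$, and put
$$\mathbf H^0=\bigoplus_pH^0(K,(V_p/T_p)(1)),\qquad\mathbf H^2=\prod_pH^2(\Y[1/p\ff_\psi],T_p(1)).$$
Let $\mathcal R$ be the set of $y\in\Phi\xi\subset H^1_\Mm(K,M(1))$ such that, for every $p$, the class $r_p(y)$ comes from $H^1(\Y[1/p\ff_\psi],T_p(1))$.

\begin{thm}\label{main}
Let $K$ be any imaginary quadratic field, and let $\psi$ be any Hecke character of $K$ of type $(a,b)$ with $a,b\ge1$. Then:
\begin{enumerate}
\item The groups $\mathbf H^0$ and $\mathbf H^2$ are finite, and $\mathcal R$ is an invertible $R$-module.
\item The map $r_\Dd:\mathcal R\otimes\R\to\Phi\gamma\otimes\R$ is an isomorphism. For every prime $p$, so is $r_p:\mathcal R\otimes\Q_p\to H^1(\Y[1/p\ff_\psi],V_p(1))$.
\item We have the equality of $R$-lattices
$$L'(\psi,0)\,R\gamma=\Fitt_R(\mathbf H^2)\,\Fitt_R(\mathbf H^0)^{-1}\,r_\Dd(\mathcal R).$$
\end{enumerate}
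\end{thm}

\begin{proof}
The group $\mathbf H^2$ is finite by Theorem \ref{finite}. The $p$-part of $\mathbf H^0$ is the torsion of $H^1(\Y[1/p\ff_\psi],T_p(1))$. It is killed by $\psi(v)\Nm v-1\neq0$ for any $v\nmid p\ff_\psi$, so $\mathbf H^0$ is finite.

If $v\mid p$, then $\psi(v)$ lies in every $\fp\mid p$, because $a,b\ge1$. So the Euler factors at $p$ are $p$-adic units, and $r_p(\xi)$ is a zeta element by Theorem \ref{det}. Lemma \ref{index} gives the assertion on $r_p$, and also
$$R\xi=\Fitt_R(\mathbf H^2)\Fitt_R(\mathbf H^0)^{-1}\mathcal R.$$
Now apply $r_\Dd$ and Theorem \ref{beil}.
\end{proof}

Taking the norm from $\Phi$ to $\Q$ gives the statement with rational coefficients.

\begin{cor}
In the situation of Theorem \ref{main}, let $\mathrm{Reg}$ be the covolume of $r_\Dd(\mathcal R)$ relative to $R\gamma$. Then
$$\prod_{\tau:\Phi\to\C}|L'(\tau\psi,0)|=\frac{\#\mathbf H^2}{\#\mathbf H^0}\,\mathrm{Reg}.$$
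\end{cor}

\section{Some examples}

Let $E$ be an elliptic curve over $K$ with complex multiplication by $\Y$ and character $\varphi$. Take $\Phi=K$ and $\psi=\varphi\Nm^l$, so that $T_p\cong T_pE(l)$. For every $l\ge1$, the group $\prod_pH^2(\Y[1/p\ff_\varphi],T_pE(l+1))$ is finite. Theorem \ref{main} is then the complete weak Tamagawa number conjecture for $L(E/K,s)$ at $s=-l$, the value studied in \cite{Ki1}.

Next take $K=\Q(i)$ and $E:y^2=4x^3-4x$. Bars \cite[\S7]{Ba1} obtains the $5$-part of the conjecture at $s=-l$ for the type $(3,0)$ with $l\ge0$, and for the type $(3,2)$ with $l\ge-1$. Theorem \ref{main} gives the conjecture at all primes in all these cases, except for the type $(3,0)$ with $l=0$, which is a first trivial zero. It also covers the types with $a\equiv b\bmod4$, such as $(4,0)$ with $l\geq1$.

At a first trivial zero, the argument of Section 6 would need a representation $W$ with $i=-1$ or $j=-1$, and it does not apply. There Theorem \ref{det} and Lemma \ref{index} show that the $\fp$-part of the weak conjecture holds if and only if the $\fp$-component of $r_p(\xi)$ is non-zero. For example, let $\psi$ be a character of $\Q(i)$ whose conductor is a power of $1+i$, and let $\fp\mid2$. Then $T_\fp(1)/\fp$ is a trivial Galois module, and $H^2(\Z[i][1/2],\Z/2)=0$. So $H^2(\Z[i][1/2],T_2(1))=0$, and the $2$-part of the weak conjecture holds for $\psi$ at the first trivial zero too.

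\begin{thebibliography}{99}\small
\bibitem{Ba1} F. Bars, On the Tamagawa number conjecture for Hecke characters, Math. Nachr. 284 (2011); arXiv:math/0701634.
\bibitem{Ba2} F. Bars, On Jannsen's conjecture for Hecke characters of imaginary quadratic fields, arXiv:math/0703882.
\bibitem{BK} S. Bloch, K. Kato, $L$-functions and Tamagawa numbers of motives, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{BW} A. Borel, N. Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., AMS, 2000.
\bibitem{BF} A. Burungale, M. Flach, The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication, arXiv:2206.09874.
\bibitem{Ch} M. Chida, On the equivariant Tamagawa number conjecture for CM elliptic curves, RIMS K\^oky\^uroku Bessatsu B4, 197--221.
\bibitem{De} C. Deninger, Higher regulators and Hecke $L$-series of imaginary quadratic fields II, Ann. of Math. 132 (1990).
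\bibitem{Ha} G. Harder, Eisenstein cohomology of arithmetic groups. The case $GL_2$, Invent. Math. 89 (1987).
\bibitem{Is} S. Ishii, On Kummer characters arising from Galois actions on the pro-$p$ fundamental groups of once-punctured CM elliptic curves, arXiv:2312.04175.
\bibitem{Ja} U. Jannsen, On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology, Galois groups over $\Q$, Springer, 1989.
\bibitem{JLK} J. Johnson-Leung, G. Kings, On the equivariant main conjecture for imaginary quadratic fields, J. reine angew. Math. 653 (2011); arXiv:0804.2828.
\bibitem{Ka1} K. Kato, Iwasawa theory and $p$-adic Hodge theory, Kodai Math. J. 16 (1993).
\bibitem{Ka2} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, Ast\'erisque 295 (2004).
\bibitem{Ki1} G. Kings, The Tamagawa number conjecture for CM elliptic curves, Invent. Math. 143 (2001).
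\bibitem{Ki2} G. Kings, Eisenstein classes, elliptic Soul\'e elements and the $\ell$-adic elliptic polylogarithm, London Math. Soc. Lecture Note Ser. 418 (2015); arXiv:1304.7161.
\bibitem{LSSW} E. Lecouturier, R. Sharifi, S.-C. Shih, J. Wang, Eisenstein cocycles for imaginary quadratic fields, arXiv:2504.19125.
\bibitem{MR} B. Mazur, K. Rubin, Kolyvagin systems, Mem. Amer. Math. Soc. 168 (2004).
\bibitem{MS} W. McCallum, R. Sharifi, A cup product in the Galois cohomology of number fields, Duke Math. J. 120 (2003).
\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, Cohomology of number fields, 2nd ed., Springer, 2008.
\bibitem{Ru} K. Rubin, The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields, Invent. Math. 103 (1991).
\bibitem{SV} R. Sharifi, A. Venkatesh, Eisenstein cocycles in motivic cohomology, arXiv:2011.07241.
\bibitem{Th} F. Thaine, On the ideal class groups of real abelian number fields, Ann. of Math. 128 (1988).
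\bibitem{We} C. Weibel, The $K$-book, AMS, 2013.
\end{thebibliography}

\end{document}
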